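\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\e{\epsilon}\def\s{\sigma}\def\vs{\varsigma}\def\om{\omega}
\def\cO{\mathcal O}\def\cM{\mathcal M}\def\cA{\mathcal A}\def\cP{\mathcal P}
\def\cJ{\mathcal J}\def\cE{\mathcal E}\def\cH{\mathcal H}\def\cK{\mathcal K}
\def\fE{\mathfrak E}\def\Fo{\mathfrak F}\def\sE{\mathsf E}\def\sF{\mathsf F}
\def\sn{\mathsf n}\def\so{\mathsf o}\def\1{\mathbf 1}
\def\Op{\operatorname{Op}}\def\ad{\operatorname{ad}}\def\Re{\operatorname{Re}}
\def\dG{d\Gamma}\def\la{\langle}\def\ra{\rangle}\def\tv{\tilde v}
\def\out{\mathrm{out}}\def\Pin{\Psi_{\mathrm{in}}}

\begin{document}
\parskip=5pt

\title[Radiation damping in non-relativistic QED]
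{Radiation damping of an electron in a slowly varying potential in non-relativistic QED}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive radiation damping from non-relativistic QED on the time scale on which it is an effect of order one. An electron of small but fixed charge moves in a well $V(\e x)$ at a fixed fraction of the speed of light. It is coupled to massless photons without infrared cutoff. We prove that, up to times of order $\e^{-2}$, it follows the classical flow given by its renormalized dispersion law on each time interval of length $\e^{-1}$, and that its energy decays according to Li\'enard's relativistic form of Larmor's formula. The main step is a resolvent estimate which shows that the electron stays locally close to its mass shell for all polynomial times, even after it has radiated an energy of order one.
\end{abstract}
\maketitle

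\section{Introduction}

In this paper we derive the decay of the orbit of a radiating electron from non-relativistic quantum electrodynamics (QED). In a potential $V(\e x)$, an electron has an acceleration of order $\e$. Classical electrodynamics predicts a radiated power of order $\e^2$, and hence a substantial loss of energy after a time of order $\e^{-2}$. We show that the Schr\"odinger dynamics of the electron and the quantized field obeys this prediction, provided the acceleration is computed from the renormalized dispersion law $E(p)$. The charge and the initial velocity do not tend to zero with $\e$. During the time considered, the electron performs of the order of $\e^{-1}$ oscillations and emits as many photons.

Our point of departure is the work of Bach, Chen, Faupin, Fr\"ohlich and Sigal \cite{BCFFS}. They proved that a slow dressed electron obeys the Schr\"odinger equation with kinetic energy $E$, for times shorter than $\e^{-2/3}$. For massive photons, Teufel and Spohn \cite{TS} reached times of order $\e^{-1}$. In both regimes the radiated energy vanishes as $\e\to0$. For heavy, slow particles, Tenuta and Teufel \cite{TT} and Tenuta \cite{Te} computed the small radiated part of the wave function. In the limit $\hbar\to0$, in which the photon cloud itself is classical, the Newton--Maxwell equations have been derived on bounded time intervals \cite{AFH,JL}. Radiation reaction for the classical equations was analyzed by Kunze and Spohn \cite{KS,Sp}, and in perturbative QED by Higuchi and Martin \cite{HM}. To our knowledge, no earlier result on the quantum model reaches the time scale $\e^{-2}$.

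We use the model of \cite{BCFFS}. The Hilbert space is $\cH=L^2(\R^3)\otimes\Fo$, where $\Fo$ is the photon Fock space, and the Hamiltonian is
\begin{equation}
H=\tfrac12\big(-i\nabla_x+\sqrt\alpha\,\mathbf A(x)\big)^2+H_f+V(\e x),
\end{equation}
\[
\mathbf A(x)=\sum_{\lambda=\pm}\int_{|k|\le1}\frac{dk}{|k|^{1/2}}\big\{\varepsilon_\lambda(k)e^{ik\cdot x}a_\lambda(k)+h.c.\big\}.
\]
Here $H_f=\dG(|k|)$ is the field energy. In Heaviside units, the square of the charge is $16\pi^3\alpha$. We assume that $V\ge0$, that $\inf V=0$, and that $V-V_\infty$ is a Schwartz function for some constant $V_\infty>0$.

Let $P_f=\dG(k)$, and let $P=-i\nabla_x+P_f$ be the total momentum. For $V=0$, the Hamiltonian is a direct integral of operators $H(p)$ over the spectrum of $P$, and $E(p):=\inf\operatorname{spec}H(p)$. For small $\alpha$, this function is $C^2$ for $|p|<1/3$, and $m_{\rm ren}=E''(0)^{-1}$ is the renormalized mass. Deleting the photons with $|k|<\vs$ yields operators $H_\vs(p)$ with normalized ground states $\Psi_\vs(p)$, whose phases we fix as in \cite{BCFFS}. Let $0\le\vartheta\le1$ be smooth, equal to $1$ for $|p|\le0.16$ and to $0$ for $|p|\ge0.19$. For $u\in L^2(\R^3)$, the \emph{dressed one-electron state} $\cJ u$ is the vector with fiber components
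\begin{equation}
(\cJ u)(p)=\vartheta(p)\,\widehat u(p)\,\Psi_\rho(p),\qquad\rho=\e^{2/3}.
\end{equation}
For the wave functions considered below, it differs by $o(1)$ from the state $\cJ_0^\rho(u)$ of \cite{BCFFS}.

We describe the electron by its macroscopic position and by the momentum it carries together with its photon cloud,
\begin{equation}\label{Xq}
X=\e x,\qquad q=-i\nabla_x+\dG\big(k\,\1_{|k|\ge\s'}\big),\qquad\s'=\e^{0.505}.
\end{equation}
This is a canonical pair with Planck constant $\e$. Let $\Op(a)$ be the anti-Wick quantization of a function $a(X,q)$. A normalized solution $\Psi(t)=e^{-itH}\Psi(0)$ defines probability measures $\varrho_t$ on $\R^6$ (the Husimi measures) through $\varrho_t(a)=\la\Psi(t),\Op(a)\Psi(t)\ra$.

Let $\Phi_s$ be the Hamiltonian flow of $h(X,p)=E(p)+V(X)$. Large momenta play no role, and in $h$ we replace $E$ by a function that is constant there; see \eqref{sE}. Along the flow, the velocity is $U=\nabla E(p)$ and the acceleration is $\dot U=-\nabla^2E(p)\nabla V(X)$. Li\'enard's formula for the radiated power reads
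\begin{equation}\label{Lienard}
\cP(X,p)=\frac{8\pi^2\alpha}{3}\,\frac{|\dot U|^2-|U\times\dot U|^2}{(1-|U|^2)^3}.
\end{equation}
Fix $0<\cE_0<\min(V_\infty,\frac1{200})$ and set $\cK=\{h\le E(0)+\cE_0\}$. This allows speeds up to about one tenth of the speed of light.

\begin{theorem}\label{main}
There is $\alpha_0>0$ such that the following holds for $0<\alpha\le\alpha_0$. Let $u^\e$ be normalized wave functions whose Husimi measures give mass $1-o(1)$ to every neighborhood of $\cK$, and suppose that $\|\Psi(0)-\cJ u^\e\|\to0$. Let $T,S<\infty$. Then, as $\e\to0$, uniformly in $0\le t\le T\e^{-2}$:
\begin{enumerate}
\item[(i)] For every $a\in C_c(\R^6)$, uniformly in $0\le s\le S$,
\[
\varrho_{t+s/\e}(a)-\varrho_t(a\circ\Phi_s)\longrightarrow0 .
\]
\item[(ii)] For every $\Theta\in C^1(\R)$,
\[
\varrho_t\big(\Theta(h)\big)-\varrho_0\big(\Theta(h)\big)+\e^2\int_0^t\varrho_{t'}\big(\Theta'(h)\,\cP\big)\,dt'\longrightarrow0 .
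\]
\end{enumerate}
\end{theorem}

Since $\Theta$ is arbitrary, (ii) is a statement about the whole distribution of the energy. It implies, for example, exponential damping with probability tending to one.

\begin{corollary}\label{cor}
Suppose, in addition, that $V$ vanishes only at $0$, and that $\nabla^2V(0)=k_0\1$ with $k_0>0$. Put $\Gamma=8\pi^2\alpha k_0/(3m_{\rm ren}^2)$. For every $\beta>0$ there is $\cE_1>0$ with the following property. If $h-E(0)$ converges in $\varrho_0$-probability to a number $\cE\in(0,\cE_1]$, then, for every $\tau>0$,
\[
\varrho_{\tau/\e^2}\Big\{\cE e^{-(1+\beta)\Gamma\tau}\le h-E(0)\le\cE e^{-(1-\beta)\Gamma\tau}\Big\}\longrightarrow1 .
\]
\end{corollary}

\begin{remark}
The proof shows that (i) holds for $t\le\e^{-J}$, for every $J$. It also shows that the lost energy is carried by photons with frequencies of order $\e$. Nothing is assumed about the flow $\Phi_s$, which may be chaotic.
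\end{remark}

\begin{remark}
By (i), $\cP$ may be replaced in (ii) by its time average along the flow. This average need not be a function of $h$, so (ii) is not a closed equation in general. We do not treat the loss of other conserved quantities, such as angular momentum. We also obtain no rate of convergence.
\end{remark}

\subsection{Outline of proof strategy}
After a time $\e^{-2}$, the state is far from the mass shell. Adiabatic theorems without a gap \cite{AE,TT} therefore do not apply. What remains true is that the \emph{neighborhood of the electron} is almost unexcited.

To express this, we fix the total energy $e$. We subtract from it the mechanical energy of the electron and the energy of the photons that have left a distance $R\ll\e^{-1}$. The result is the \emph{excess energy} $\cM$, constructed in Section \ref{sec2}. It varies slowly. In Section \ref{sec3} we show that $\cM$ does not cross a threshold $\lambda\sim\e^{0.51}$, up to errors $O(\e^\infty)$. The reason is that an excess energy of order $\lambda$ can only be stored in soft photons, and these escape faster than the external force can supply energy.

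Because $\lambda^2\ll\e$, the quantum fluctuations of the acceleration at frequencies below $\lambda$ are smaller than the external force. In Sections \ref{sec4} and \ref{sec5} we use this to derive Newton's law and to compute the radiation. Conservation of energy then gives (ii).

Several tools are borrowed. Nested positive commutator estimates go back to Sigal and Soffer; see \cite{HSS}. The radial photon position was used in \cite{HS}, and the splitting of Fock space in \cite{DG}. Escape of photons from a slow electron without external potential is studied in \cite{FGS,CFFS}. The operator $Y$ in Section \ref{sec4} is Kato's adiabatic generator. Appendix \ref{app} adapts Kato's derivation of smoothness from a positive commutator \cite{Ka}.

\section{Infrared cut-offs and construction of the excess energy}\label{sec2}

We work in the fiber representation, with annihilation operators $b(k)=e^{ik\cdot x}a(k)$, and we write $k=\om n$ with $|n|=1$. A one-photon wave function is a vector field orthogonal to $n$, square integrable with respect to $d\om\,dn$. Let $\pi_n$ be the projection onto $n^\perp$, let $g=\sqrt{\alpha\om}\,\1_{\om\le1}\pi_n$, and let $\phi(f)=b^*(f)+b(f)$. Then
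\begin{equation}
H=\tfrac12v^2+H_f+V(X),\qquad v=P-P_f+\phi(g),\qquad X=i\e\nabla_P .
\end{equation}
We will use the pull-through formula
\begin{equation}\label{pull}
b(k)H=H_\om b(k)+g(k)v,\qquad H_\om:=e^{ik\cdot x}(H+\om)e^{-ik\cdot x}=H+\om(1-n\cdot v)+\tfrac12\om^2 .
\end{equation}

\subsection{The mass shell}
The following known facts are our only spectral input.

\begin{proposition}\label{shell}
For every $\delta>0$ there is $c_0\in(0,\frac12]$ such that, for all sufficiently small $\alpha$, all $|p|<1/3$ and all $0<\vs\le1$:
\begin{enumerate}
\item The ground state energy $E_\vs(p)$ of $H_\vs(p)$ is a simple eigenvalue, with a gap of at least $c_0\vs$. Moreover, $H_\vs(p-k)\ge E_\vs(p)-\frac12|k|$ for all $k$.
\item $E_\vs\to E$ in $C^2$ as $\vs\to0$. Also $|\nabla E_\vs(p)-p|\le C\alpha|p|$ and $|\nabla E_\vs-\nabla E|\le C\vs^{1-\delta}$.
\item $\|\nabla_p\Psi_\vs(p)\|\le C_\alpha\vs^{-\delta}$.
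\item For $\rho<\vs$ we have $\|\Psi_\rho-W(\mathsf f)\Psi_\vs\|\le C\vs^{1-\delta}(1+|\log\vs|)$. Here $W(\mathsf f)$ is the Weyl operator creating the coherent amplitude
\[
\mathsf f=-\sqrt{\alpha/\om}\;\1_{[\rho,\vs]}(\om)\,\frac{\pi_n\nabla E_\rho}{1-n\cdot\nabla E_\rho}.
\]
\end{enumerate}
\end{proposition}

For (1), see statements (I1) and (I4) of the main theorem of \cite{CFP}, and Section II of \cite{FP}. For (2) and (4), see \cite[Propositions 2.1, 5.1 and Corollary 5.2]{BCFFS}. For (3), note that $\Psi_\vs$ is real, so that $\nabla\Psi_\vs=-(H_\vs-E_\vs)^{-1}(\nabla H_\vs-\nabla E_\vs)\Psi_\vs$. Inequality (I.41) of \cite{FP} bounds the square of the resolvent, in the state $(\nabla H_\vs-\nabla E_\vs)\Psi_\vs$, by $C_\alpha\vs^{-2\delta}$ on a contour around $E_\vs$. The maximum principle gives (3).

Let $q$ be $P$ minus the momentum of the photons in any range of frequencies. Since $\phi(g)^2\le C\alpha(H_f+1)$, we have
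\begin{equation}\label{crude}
\tfrac12v^2+H_f\ge\tfrac12\min(|q|,1)^2-C\sqrt\alpha,\qquad H_\vs(p)\ge\tfrac12\min(|p|,1)^2-C\sqrt\alpha .
\end{equation}
In particular, $H\ge E(0)+V(X)$, by (2). We also have
\begin{equation}\label{Ediff}
|E_\vs-E|\le C\sqrt\alpha\,\vs .
\end{equation}
Indeed, let the superscript $<$ refer to photons below $\vs$. The coupling to these photons is form bounded by $C\sqrt\alpha\,\big(\vs H_\vs(p-P_f^<)+H_f^<+\vs\big)$. Now use (1) for the lower bound on $E$, and the trial vector $\Psi_\vs$ for the upper bound.

Let $\Upsilon$ be smooth, with $0\le\Upsilon'\le1$, $\Upsilon(x)=x$ for $x\le0.02$, and $\Upsilon$ constant for $x\ge0.04$. Put
\begin{equation}\label{sE}
\sE_\vs=\Upsilon(E_\vs),\qquad\sE_0=\Upsilon(E),\qquad h=\sE_0+V .
\end{equation}
These functions are understood to be constant for $|p|\ge0.3$. By \eqref{crude}, $H_\vs(p)\ge\sE_\vs(p)$ for all $p$, with $\sE_\vs=E_\vs$ on the support of $\vartheta$.

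\subsection{Scales and conventions}
Besides $\s'=\e^{0.505}$ and $\rho=\e^{2/3}$, we fix
\begin{equation}
\begin{gathered}
\s=\e^{0.51},\qquad\lambda=c_0\s/20,\qquad\mu=\e^{0.55},\\
\kappa=\e^{0.8},\qquad R=\e^{-0.805},\qquad\ell=\e/\kappa=\e^{0.2}.
\end{gathered}
\end{equation}
Quantities of order $O(\e^\infty)$ are called \emph{negligible} and are dropped without comment. We write $x\prec y$ if $x\le C\e^{-C\delta}y$, up to a negligible error. In products and commutators with $j$ factors, the loss may be $\e^{-Cj\delta}$. We fix $\delta$ so small that these losses do not affect the finitely many strict inequalities between exponents used below. Then we take $\alpha$ small. Constants that multiply explicit powers of $\alpha$ do not depend on $\alpha$ or $V$.

Let $\Lambda=\la P\ra+H_f$. We write $B=\cO(m)$, and say that $B$ has \emph{size} $m$, if there is $r$ such that $\|\Lambda^jB\Lambda^{-j-r}\|\prec m$ for all $j$. A family of vectors is \emph{tempered} if $\|\Lambda^j\xi\|\le C_j\e^{-J}$ for all $j$, with $J$ independent of $j$. By interpolation, $\|\Lambda^r\xi\|\prec\|\xi\|$ for such vectors. Hence
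\begin{equation}\label{temp}
B=\cO(m)\quad\Longrightarrow\quad\|B\xi\|\prec m\|\xi\| .
\end{equation}
All vectors below are tempered, because powers of $\Lambda$ and of $H+1$ control each other, and likewise for $H_\vs(p)$.

We recall the usual commutator expansions. Let $\cA$ be self-adjoint, let $\nu\le\e^c$ for some $c>0$, and let $e^{it\cA}$ be bounded on the domains of all powers of $\Lambda$ for $|t|\le1/\nu$. In $F(\cA)$, with $F'\in C_c^\infty$, we cut off the Fourier transform of $F$ at $|t|\sim1/\nu$. This change is negligible and makes $F(\cA)$ preserve temperedness. Suppose that $\ad_\cA^jB=\cO(m\nu^j)$ for all $j\ge1$, with $m\le\e^{-C}$. Then Taylor's formula shows that $B$ is \emph{local in} $\cA$, meaning that $F_1(\cA)BF_2(\cA)$ is negligible if $F_1$ and $F_2$ have disjoint supports. Moreover, if $G,\tilde G\in C_c^\infty$ and $\tilde G=1$ near the support of $G$, then
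\begin{equation}\label{exp}
\begin{gathered}{}
[B,G]=[B,\cA]G'+\cO(m\nu^2)\tilde G,\qquad[G,[B,G]]=\tilde G\,\cO(m\nu^2)\,\tilde G,\\
[B,F]=G[B,\cA]G+\tilde G\,\cO(m\nu^3)\,\tilde G\quad\text{if }F'=G^2 .
\end{gathered}
\end{equation}
The last formula holds because $\frac{F(x)-F(y)}{x-y}-G(x)G(y)$ vanishes to second order at $x=y$.

\begin{lemma}\label{formlem}
Let $S\ge0$ and $B$ have size $1$, and let $[S,B]=\cO(\beta^2)$. Then
$\|S^{1/2}B\xi\|\prec\|S^{1/2}\xi\|+\beta\|\xi\|$.
\end{lemma}
\begin{proof}
We have $\|S^{1/2}B\xi\|^2\le\|S^{1/2}\xi\|\,\|S^{1/2}B^*B\xi\|+\|B\xi\|\,\|[S,B]\xi\|$. Apply this inequality again with $B^*B$ in place of $B$, and continue. After $j$ steps, the remaining factor is polynomially bounded and enters with the exponent $2^{-j}$.
\end{proof}

\subsection{Splitting of the field}
Let $\chi_1,\chi_2$ be smooth functions of $\om/\s$ with $\chi_1^2+\chi_2^2=1$, such that $\chi_1=1$ for $\om\le\s/2$ and $\chi_1=0$ for $\om\ge0.9\s$. The isometry $f\mapsto(\chi_1f,\chi_2f)$ embeds our model into one with two kinds of photons. The \emph{soft} photons have arbitrary frequencies and form factor $\chi_1g$. The \emph{hard} photons have frequencies $\om\ge\s/2$ and form factor $\chi_2g$. The embedding intertwines $H$, $P$ and $X$, and we keep the notation.

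Let $\vs\in\{\s,\s'\}$. Hard photons with $\om<\vs$ are called \emph{edge} photons. The superscript $<$ refers to all soft and edge photons. Put
\[
q=P-P_f^<,\qquad A=\phi(g\1_{\om<\vs}),\qquad v'=v-A,
\]
\[
D=H_\vs(q)-\sE_\vs(q)\ge0,\qquad U=\nabla\sE_\vs(q),\qquad\tv=v'-U .
\]
For $\vs=\s'$, this $q$ is the one in \eqref{Xq}. We have
\begin{equation}\label{split}
H=D+\sE_\vs(q)+V(X)+H_f^<+v'\cdot A+\tfrac12A^2 .
\end{equation}
Let $\Pi_\vs(p)$ be the projection onto $\Psi_\vs(p)$. Put $\Pi=(\vartheta\Pi_\vs)(q)$ and $\Pi^\perp=\vartheta(q)-\Pi$. Then $D\Pi=0$, and $D\ge c_0\vs$ on the range of $\Pi^\perp$.

\begin{lemma}\label{reg}
For all $\beta>0$,
\begin{equation}\label{soft}
|\la\xi,\tv\xi'\ra|\le C\beta^{-1}\|(D+\beta^2)^{1/2}\xi\|\,\|(D+\beta^2)^{1/2}\xi'\| .
\end{equation}
Moreover, $\nabla^j\Pi=\cO(\vs^{-(j-1)/2})$ for $j\ge1$, and $\sE_\vs,\sE_\rho$ have $C^3$ norms $\prec1$.
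\end{lemma}
\begin{proof}
The operator $H_\vs(q+k)=H_\vs(q)+k\cdot v'+k^2/2$ is bounded below by $\sE_\vs(q+k)$, and $\sE_\vs$ is bounded in $C^2$. Hence $\pm k\cdot\tv\le D+Ck^2$ for all $k$, which gives \eqref{soft}. By \eqref{soft} with $\beta^2=\vs$ and the gap, $\Pi_\vs$ is analytic and bounded within a distance $c\sqrt\vs$ of the support of $\vartheta$. Thus $\nabla^j\Pi=\cO(\vs^{-j/2})$. The stated bound follows by interpolating between this estimate, for large $j$, and Proposition \ref{shell}(3). Finally, in any direction, $\partial^3E_\vs=6\la\partial\Psi_\vs,(\partial H_\vs-\partial E_\vs)\partial\Psi_\vs\ra$.
\end{proof}

If $B(q)$ acts on the photons above $\vs$ and $B,\nabla B=\cO(m)$, then the pull-through formula gives $[A,B]=\cO(m\vs^{3/2})$. Also $[V,B]=\cO(m\e)$. By \eqref{split},
\begin{equation}\label{comm}
[H,B]=[D,B]+[\tv,B]\cdot A+\cO(m\vs^{3/2}).
\end{equation}

\subsection{The excess energy}
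Extend soft one-photon wave functions by zero to $\om\in\R$, and let $s=i\partial_\om$. This is the radial position of a photon relative to the electron, and $i[\om,s]=1$. Let $\chi$ be a smooth function of $\om/\kappa$, with $0\le\chi\le1$, $\chi=0$ for $\om\le\kappa$ and $\chi=1$ for $\om\ge2\kappa$. Put $\zeta=\om^{1/2}\chi$. On the soft photons we define
\[
N[F]=\dG\big(\zeta F(s/R)\zeta\big),\qquad w(y)=\frac2{1+e^y},\qquad N=N[w],\qquad N'=N[-w'],
\]
\[
\om_\out=\om-\zeta w(s/R)\zeta,\qquad H_\out=\dG(\om_\out),\qquad P_\out=\dG(n\om_\out).
\]
Thus $N$ is the energy of the soft photons that have not yet left. Note that $w(0)=1$ and $0\le N'\le N$. We set
\[
\bar N=H_f^<-H_\out=N+H_{\rm edge},\qquad q_1=P-P_\out .
\]
The operators $\bar N$ and $q_1-q$ commute, and $|q_1-q|\le\bar N$.

Put $g^0=(1-\chi^2)g$, $A^0=\phi(g^0)$ and $A^1=A-A^0$. Then
\[
\om_\out\chi_1g=\om g^0+g^1,\qquad g^1:=\zeta\,(1-w(s/R))\,\zeta\chi_1g .
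\]
If $\|\1_{s>R}f\|$ is negligible, then $\|b(\zeta f)\xi\|\le C\|f\|\,\|N^{1/2}\xi\|$. Since $\kappa R=\e^{-0.005}$, this applies to $\chi^2\chi_1g$ and to $g^1$. Using also $|1-w(y)|\le|y|$, we obtain
\begin{equation}\label{fields}
\begin{gathered}
\|A^1\xi\|\le C\sqrt{\alpha\vs}\,\|(\bar N+\vs)^{1/2}\xi\|,\qquad A^0=\cO(\kappa^{1/2}),\\
\|\phi(ig^1)\xi\|\le C\sqrt{\alpha\s}\,R^{-1}\|(N+\s)^{1/2}\xi\| .
\end{gathered}
\end{equation}
Factors $n_j$ or $i$ in the form factors do not affect these bounds. A factor $\om$ improves the first by $\vs$ and the second by $\kappa$.

Let $\sE$ be obtained from $\sE_\rho$ by smoothly cutting off its Fourier transform at $|y|=1/\ell$. Apart from its constant part, Lemma \ref{reg} gives
\begin{equation}\label{moll}
\begin{gathered}
\|\nabla^j(\sE-\sE_\rho)\|_\infty\prec\ell^{3-j}\quad(j\le2),\qquad|\nabla\sE|\le0.35,\\
\|\la y\ra\widehat\sE\|_{L^1}\prec1,\qquad\|\la y\ra^2\widehat\sE\|_{L^1}\prec\ell^{-1/2}.
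\end{gathered}
\end{equation}
With $U_1=\nabla\sE(q_1)$, we define, for a total energy $e$,
\begin{equation}
\fE=V(X)+H_\out+\sE(q_1)+\Re\,U_1\cdot A^0,\qquad\cM=e-\fE .
\end{equation}

\begin{lemma}\label{slow}
Let $Z,Z'$ be components of $X,P,H_\out,P_\out,A^0$. Then $[Z,Z']=\cO(\e)$. Let $B$ be one of $H,H_f,v,A,q,Z,N[F]$, where $F'$ is a Schwartz function. Then every $j$-fold commutator of $B$ with operators $Z$ has size $\kappa^j$, and
\begin{equation}\label{ads}
\ad^j_\fE B=\cO(\kappa^j).
\end{equation}
The operator $\cA=\cM/\lambda$ is self-adjoint, and \eqref{exp} applies to these $B$ with $m=1$ and $\nu=\kappa/\s=\e^{0.29}$. The operators $\vartheta(q)$ and $\nabla^j\Pi$ are local in $\cA$.
\end{lemma}
\begin{proof}
The operators $\zeta F(s/R)\zeta$ are pseudodifferential, with symbols of order $\om$ supported in $\om\ge\kappa\gg1/R$. Each commutator with $\om$ or $\om_\out$ gains a factor $1/R$. Let $f$ be a form factor supported in $\om\le\s$, with $|\partial_\om^jf|\le C_j\om^{1/2-j}$. Then $\om_\out f=\om(1-\chi^2)f+\zeta(1-w)\zeta f$. Since $w(0)=1$, Taylor expansion of $w$ shows that this is $\kappa$ times a form factor of the same type. Commutators with $X$ and $P$ gain $\e$. A commutator of $A^0$ with one of the operators $\dG(\cdot)$ above has size $\kappa^{3/2}\le\e$. This proves the statements about $Z$.

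Write $\sE(q_1)$ and $U_1$ as integrals of $e^{iy\cdot q_1}$ over $|y|\le1/\ell$, and use Duhamel's formula. In $\ad_\fE^jB$, each new factor $\fE$ enters with one power of its own variable $y$, which costs nothing by \eqref{moll}. It gains $\kappa$ when commuted with a descendant of $B$. It gains $\e/\ell=\kappa$ when commuted with an exponential left by an earlier factor. The additional power of $y$ in $U_1\cdot A^0$ is compensated by $\kappa^{1/2}\le\ell$. This proves \eqref{ads}.

Likewise $\|[\fE,\Lambda^j]\Lambda^{-j}\|\prec\kappa$. This gives self-adjointness, by the commutator theorem, and the required bound on $e^{it\cA}$. Finally, $\ad_\fE^je^{iy\cdot q}=\cO((\kappa\la y\ra)^j)$, and the Fourier transform of $\Pi$ is negligible beyond $|y|\sim\e^{-\delta}\s^{-1/2}$. Locality follows because $\kappa\s^{-1/2}=\e^{0.545}\ll\lambda$.
\end{proof}

We will also use the following consequence of the resolvent formula for the square root. If $S=\bar N+\alpha\vs$ or $S=N'+\alpha\vs$, then
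\begin{equation}\label{root}
[S,B]=\cO(m)\quad\Longrightarrow\quad[S^{1/2},B]=\cO(m\vs^{-1/2}).
\end{equation}
The resolvents of $S$ obey the usual bounds on the domains of the powers of $\Lambda$, since $\kappa\ll\vs$. For later use, note that $[S,v]$ and $[S,H]$ have size $\vs^{3/2}$, and that $[S,U_1]$ has size $\kappa\ell^{-1/2}=\e^{0.7}$.

Put $\|\xi\|_*^2=\la\xi,(D+\bar N+\vs)\xi\ra$. Since $\frac12v'^2\le D+C$, we have $\sqrt\vs\,(\|v'\xi\|+\|v\xi\|)\le C\|\xi\|_*$.

\begin{proposition}\label{static}
For $\vs\in\{\s,\s'\}$,
\begin{align}
|\la\xi,(v-U_1-\tv)\xi'\ra|&\prec\e^{0.4}\vs^{-1}\|\xi\|_*\|\xi'\|_*,\label{vU}\\
|\la\xi,(H-\fE-D-\bar N)\xi\ra|&\le\tfrac25\la\xi,\bar N\xi\ra+C\sqrt\alpha\,\|\xi\|_*^2 .\label{stat}
\end{align}
If $\1(\cM>3\lambda)\xi$ is negligible and $\la\xi,(D+\bar N)\xi\ra\ge c_0\vs\|\xi\|^2$, then
\begin{equation}\label{coer}
\|\xi\|_*^2\le C\la\xi,(H-e)\xi\ra .
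\end{equation}
\end{proposition}
\begin{proof}
We have $v-U_1-\tv=A+(\nabla\sE_\vs-\nabla\sE)(q)+\big(\nabla\sE(q)-\nabla\sE(q_1)\big)$. The first two terms obey \eqref{vU}, by \eqref{fields}, Proposition \ref{shell}(2) and \eqref{moll}. Write the third as a Fourier integral and apply Duhamel's formula. By Lemma \ref{formlem}, $e^{iy\cdot q}$ and $e^{iy\cdot q_1}$ are bounded in the form norm of $\bar N+\vs$ for $|y|\le1/\ell$. Since $|q_1-q|\le\bar N$, the third term contributes $\prec\ell^{-1/2}\|\xi\|_*\|\xi'\|_*$. This proves \eqref{vU}.

By \eqref{split},
\begin{multline*}
H-\fE-D-\bar N=(\sE_\vs-\sE)(q)+\big(\sE(q)-\sE(q_1)\big)\\
+v'\cdot A^1+\Re\,(v'-U_1)\cdot A^0+\tfrac12A^2 .
\end{multline*}
The first, third and fifth terms are bounded by $C\sqrt\alpha\|\xi\|_*^2$, by \eqref{Ediff}, \eqref{moll} and \eqref{fields}. Lemma \ref{formlem} gives $\|A^0\xi\|_*\prec\kappa^{1/2}\|\xi\|_*$. Hence the fourth term is $\prec(\kappa/\vs)^{1/2}\|\xi\|_*^2$, by \eqref{soft} and \eqref{vU}.

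For the second term, note that $q+\tau(q_1-q)$ has commuting components for each $\tau$. Therefore
\[
\sE(q_1)-\sE(q)=\int_0^1\nabla\sE\big(q+\tau(q_1-q)\big)\,d\tau\cdot(q_1-q)+\cO(\e^{0.7}).
\]
Commute $(\bar N+\alpha\vs)^{1/2}$ through the integral by \eqref{root}. This bounds the second term by $0.35\la\xi,\bar N\xi\ra+C\alpha\|\xi\|_*^2$, and \eqref{stat} follows.

Finally, $H-e=(H-\fE)-\cM$ and $3\lambda\le3c_0\vs/20$. So \eqref{stat} implies \eqref{coer} for small $\alpha$.
\end{proof}

\section{Control of the excess energy}\label{sec3}

In this section $\vs=\s$. The following estimate is the main step of the paper. It holds uniformly in $e$.

\begin{theorem}\label{barrier}
Let $0\le e\le0.006$, and let $\gamma=\e^J$ with $J\ge3$. Let $\Pin$ be tempered. Suppose that
\begin{equation}\label{hyp}
\1(\cM\ge\lambda)\Pin\qquad\text{and}\qquad\1_{s\le-R/2}\,\zeta\,b(\cdot)\Pin
\end{equation}
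are negligible, where $b(\cdot)$ annihilates a soft photon. Put $\Psi=(H-e-i\gamma)^{-1}\Pin$. Then $\1(\cM\ge2\lambda)\Psi$ is negligible.
\end{theorem}

The proof uses the next lemma twice.

\begin{lemma}\label{nested}
Let $\hat H$ be self-adjoint with $\ad^j_\cA\hat H=\cO(\nu^j)$, as in \eqref{exp}, and let $\nu_0\ge\e^{-c}\nu^3$. Let $\Psi$ be tempered, and let $\1(\cA\ge1)(\hat H-e-i\gamma)\Psi$ be negligible. Suppose that for every real $G\in C_c^\infty(1,2)$ there is $\tilde G\in C_c^\infty(1,2)$ such that
\begin{equation}\label{drift}
\la G(\cA)\Psi,i[\hat H,\cA]G(\cA)\Psi\ra\le-\nu_0\|G(\cA)\Psi\|^2+\e^c\nu_0\|\tilde G(\cA)\Psi\|^2 .
\end{equation}
Then $\1(\cA\ge2)\Psi$ is negligible.
\end{lemma}
\begin{proof}
Let $F(x)=\int_{-\infty}^xG^2$. The equation for $\Psi$ gives $\la\Psi,i[\hat H,F]\Psi\ra=2\gamma\la\Psi,F\Psi\ra$. By \eqref{exp} and \eqref{drift}, after enlarging $\tilde G$,
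\[
2\gamma\la\Psi,F\Psi\ra+\nu_0\|G\Psi\|^2\prec\e^c\nu_0\|\tilde G\Psi\|^2 .
\]
By iteration, $G\Psi$ is negligible for every $G$. Hence so is $\la\Psi,F\Psi\ra$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{barrier}]
\emph{Step 1. There are no incoming photons.} Consider $\eta=\zeta\,b(\cdot)\Psi$ as an $\cH$-valued function of $\om\in\R$ and $n$, and add $|\om|$ to the weight $\Lambda$. By \eqref{pull},
\[
(H_\om-e-i\gamma)\eta=\zeta\,b(\cdot)\Pin-\zeta\chi_1g\,v\Psi .
\]
The right side is negligible for $s\le-R/2$. We apply Lemma \ref{nested} with $\hat H=H_\om$, $\cA=-2s/R$ and $\nu=\nu_0=1/R$. Here
\[
i[H_\om,\cA]=-\tfrac2R\big(1-n\cdot(v-\om n)\big),\qquad\tfrac12(v-\om n)^2\le H_\om-\om .
\]
The vector $G(\cA)\eta$ is supported in $\om\ge0$, up to a negligible error. By \eqref{exp}, the expectation of $H_\om-e$ in it is $\prec R^{-2}\|\tilde G\eta\|^2$. Since $\sqrt{2e}<1/2$, \eqref{drift} holds.

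Let $\theta_-$ be smooth, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. We have shown that $\la\Psi,N[\theta_-^2]\Psi\ra$ is negligible. Moreover, $w\le-9w'+2\theta_-^2$, so that
\begin{equation}\label{NN}
N\le9N'+2N[\theta_-^2].
\end{equation}

\emph{Step 2. The commutator.} Let $N'_j$ and $N'_{jl}$ denote $N'$ with factors $n_j$ and $n_jn_l$ inserted. Repeated indices are summed, and real parts of operators are understood. A dot denotes $i[H,\cdot\,]$. Direct computation gives $\dot V=\e\nabla V\cdot v$ and
\begin{align*}
\dot H_\out&=R^{-1}(N'-v_lN'_l)-v_l\,\phi(i\om g^0_l+ig^1_l),\\
\dot q_{1,j}&=-\e\partial_jV-R^{-1}(N'_j-v_lN'_{jl})+v_l\,\phi(ik_jg^0_l+in_jg^1_l),\\
\dot A^0_j&=\phi(i\om g^0_j)-v_l\,\phi(ik_lg^0_j).
\end{align*}
By \eqref{moll} and Lemma \ref{slow}, the chain rule for $\sE(q_1)$ and $U_1\cdot A^0$ holds with an error of size $\kappa^2\ell^{-1/2}=\e^{1.5}$. Moving the factors $U_1$ costs no more than that. Hence
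\begin{equation}\label{Edot}
i[H,\fE]=R^{-1}T_1+T_2+T_3+T_4+\cO(\e^{1.5}),
\end{equation}
where
\begin{gather*}
T_1=N'-(v_l+U_{1,l})N'_l+v_lN'_{jl}U_{1,j},\qquad T_2=(v-U_1)\cdot\sF,\\
T_3=-v_l\,\phi(ig^1_l)+U_{1,j}v_l\,\phi(in_jg^1_l),\qquad T_4=A^0\cdot\nabla^2\sE(q_1)\,\dot q_1,\\
\sF_l=\e\partial_lV-\phi(i\om g^0_l)+U_{1,j}\big(\phi(ik_jg^0_l)-\phi(ik_lg^0_j)\big).
\end{gather*}
In $T_2$ we have used that the last bracket is antisymmetric in $j,l$. The force $\sF$ has size $\e$, and Lemma \ref{formlem} gives
\begin{equation}\label{Fbound}
\|\sF\xi\|_*\prec\e\|\xi\|_*,\qquad\|D^{1/2}\sF\xi\|\prec\e\big(\|D^{1/2}\xi\|+\e^{0.4}\|\xi\|\big).
\end{equation}
Also $\|\dot q_1\xi\|\prec\e\|\xi\|+R^{-1}\|\xi\|_*$, because $\|N'\xi\|\prec\|N'^{1/2}\xi\|$ by interpolation. Let $|T|_*$ be the best constant in $|\la\xi,T\xi'\ra|\le|T|_*\|\xi\|_*\|\xi'\|_*$. From Lemma \ref{formlem}, \eqref{soft}, \eqref{fields} and \eqref{vU} we obtain
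\begin{equation}\label{Tb}
|T_1|_*\prec1,\qquad|T_2|_*\prec\e\s^{-1/2},\qquad|T_3|_*\le C\sqrt\alpha/R,\qquad|T_4|_*\prec\e^{1.4}/\s .
\end{equation}

\emph{Step 3. The excess energy is carried by soft photons.} Let $\cA=\cM/\lambda$, let $G\in C_c^\infty(1,2)$, and put $\psi=G(\cA)\Psi$. Write $\sn=\|\tilde G(\cA)\Psi\|$, where $\tilde G$ may be enlarged finitely many times. Let $\so$ denote any term bounded by $\e^c\s\sn^2$. We write $\la B\ra=\la\psi,B\psi\ra$, and recall that $\nu=\e^{0.29}$.

We use \eqref{exp}, Step 1, and the identity $2GBG=G^2B+BG^2+[G,[B,G]]$. They give
\begin{equation}\label{quasi}
\|(H-e)\psi\|\prec\nu\sn,\qquad|\la H-e\ra|+\la N[\theta_-^2]\ra\prec\nu^2\sn^2 .
\end{equation}
The last quantity is $\so$. Since $H-\fE=H-e+\cM$, it follows from \eqref{stat} that
\begin{equation}\label{psiQ}
\|\psi\|_*^2\le C\s\|\psi\|^2+\so .
\end{equation}
The same holds with $G'$ in place of $G$. Inserting \eqref{Edot} and \eqref{Tb} into the first formula of \eqref{exp}, we find that, for all $\xi$,
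\begin{equation}\label{res}
|\la\xi,(H-e)\psi\ra|\prec\big(\e/\s+\nu^2\s^{-1/2}\big)\|\xi\|_*\,\sn\prec\e^{0.325}\|\xi\|_*\,\sn .
\end{equation}
We now take three operators $B$, put $\xi=B\psi$, and use
\[
\la\xi,(H-e)\xi\ra=\la B\xi,(H-e)\psi\ra+\la\xi,[H,B]\psi\ra .
\]

First let $B=1-\vartheta(q)$. By \eqref{crude}, the left side is at least $c\|\xi\|^2$. We have $\|B\xi\|_*\prec\|\xi\|$ and $[H,B]=\cO(\s^{3/2})$. Hence $\|\xi\|\prec\e^{0.325}\sn$.

Next let $B=\Pi^\perp$. This operator is local in $\cA$, so \eqref{coer} applies to $\xi$. Also $B\xi=\vartheta(q)\xi$, and $\|\vartheta(q)\xi\|_*\prec\|\xi\|_*$. By \eqref{comm}, and by \eqref{soft} with $\beta\to0$,
\[
|\la\xi,[H,B]\psi\ra|\le C\|D^{1/2}\xi\|\,\|A\psi\|+\|\xi\|\,\|\cO(\s^{3/2})\psi\|\prec\e^{0.4}\|\xi\|_*\,\sn .
\]
Hence $\|\xi\|_*\prec\e^{0.325}\sn$. Since $D\Pi=0$, these two cases give
\begin{equation}\label{Dsmall}
\|D^{1/2}\psi\|\prec\e^{0.325}\sn .
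\end{equation}

Finally let $B$ be the projection onto the states containing an edge photon. It commutes with $\cM$, $D$ and $\bar N$, and \eqref{coer} applies again. The commutator $[v,B]$ has norm at most $C\sqrt\alpha\,\s$. So $|\la\xi,[H,B]\psi\ra|\le C\sqrt\alpha\|\xi\|_*\|\psi\|_*$, and therefore $\la H_{\rm edge}\ra\le C\alpha\s\|\psi\|^2+\so$.

On the other hand, $\la H-\fE\ra\ge\lambda\|\psi\|^2-\so$. By \eqref{stat}, \eqref{psiQ} and \eqref{Dsmall}, we conclude that $\la N\ra\ge\frac13\lambda\|\psi\|^2-\so$ if $\alpha$ is small. With \eqref{NN} and \eqref{quasi}, this gives
\begin{equation}\label{flux}
\la N'\ra\ge\tfrac1{27}\lambda\|\psi\|^2-\so .
\end{equation}

\emph{Step 4. These photons escape.} Put $S=N'+\alpha\s$ and $\psi_1=S^{1/2}\psi$. By \eqref{root} and \eqref{quasi}, $\|(H-e)\psi_1\|\prec\nu\sn$, and $\nu\ll\sqrt\s$. Since $\frac12v^2\le H$, it follows that $\|v\psi_1\|^2\le2e\|\psi_1\|^2+\so$. Also $|U_1|\le0.35$.

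The vector $(N'_j/S)$ and the matrix $(N'_{jl}/S)$ have commuting entries and norm at most $1$. Commuting $S^{1/2}$ through $v$ and $U_1$ by \eqref{root}, we get
\[
\la T_1\ra\ge\la N'\ra-(0.15+0.35+0.15\cdot0.35)\|\psi_1\|^2-\so\ge0.4\la N'\ra-\alpha\s\|\psi\|^2-\so .
\]
Next we use \eqref{soft} with $\beta=\e^{0.325}$, together with \eqref{vU}, \eqref{Fbound} and \eqref{Dsmall}. This gives $|\la T_2\ra|\prec\e^{1.325}\sn^2$. Since $\s/R=\e^{1.315}$, this term is $\so/R$. So are $\la T_4\ra$ and the remainder in \eqref{Edot}. By \eqref{Tb} and \eqref{psiQ}, $|\la T_3\ra|\le(C\sqrt\alpha\,\s\|\psi\|^2+\so)/R$.

For small $\alpha$, \eqref{flux} therefore yields
\[
\la i[H,\fE]\ra\ge R^{-1}\big(\tfrac1{100}\lambda\|\psi\|^2-\so\big).
\]
This is \eqref{drift} with $\nu_0=1/(100R)$. Since $\nu^3=\e^{0.87}\ll\nu_0$, Lemma \ref{nested} completes the proof.
\end{proof}

\section{The motion of the dressed electron}\label{sec4}

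From now on $\vs=\s'$. Let $\hat h=\sE(P)+V(X)$ and $\mu_0=\e^{0.58}$. Fix $c_1>0$ such that $\cE_0+3c_1<\min(V_\infty,\frac1{200})$. In this section and the next, $u$ is normalized and has $\hat h$-spectral support in $[e-\mu_0,e+\mu_0]$, where $e\le E(0)+\cE_0+2c_1$. All estimates are uniform in $u$ and $e$.

\subsection{A solution with small excess energy}
We use the standard localization to the classically allowed region. Suppose that $H\ge F(Z)$, where $Z=X$ or $Z=q$. Then the spectral subspace $H\le e+\mu$ is localized in $\{F(Z)\le e+c\}$ for each $c>0$, up to negligible errors. To see this, choose a cutoff $F_1\ge0$, supported in that set, with $H+F_1(Z)\ge e+c/2$. Compare a smooth energy cutoff of $H$ with that of $H+F_1(Z)$, which vanishes, by commuting a cutoff in $Z$ repeatedly through the resolvents. The same argument applies to $\hat h$.

In particular, $u$ is localized in $|P|\le0.15$. By Proposition \ref{shell}(3), commuting $V(X)$ with $\Psi_\rho(P)$ costs $\prec\e$. The coupling to photons below $\rho$ contributes $O(\rho)$ on $\cJ u$, and $|\sE-\sE_\rho|\prec\ell^3$. Hence
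\begin{equation}\label{inter}
\|(H\cJ-\cJ\hat h)u\|+\|(\hat h\cJ-\cJ\hat h)u\|\prec\e^{0.6}.
\end{equation}
This bound uses only the localization in $P$.

Fix $\theta\in C_c^\infty(-1,1)$, equal to $1$ near $0$.

\begin{lemma}\label{init}
There is a tempered vector $\Pin\in\cH$ with $\|\Pin-\cJ u\|=o(1)$ that satisfies \eqref{hyp} for all energies in $[e-\mu,e+\mu]$.
\end{lemma}
\begin{proof}
Take $\mathsf f$ as in Proposition \ref{shell}(4), with cutoffs $\rho$ and $\s$. Smooth its lower edge over a relative width $1/|\log\e|$, which changes it by $o(1)$ in norm. Let $\Psi'$ have fiber components $\vartheta\,\widehat u\,W(\mathsf f)\Psi_\s$, and put $\Pin=\theta((\hat h-e)/\mu)\Psi'$. By \eqref{inter}, $\Pin=\cJ u+o(1)$.

In each fiber, the soft photons of $\Psi'$ are in a coherent state. Its amplitude is smooth and supported in $[\rho,\s]$, and $\rho\gg\kappa\gg1/R$. So the amplitude is negligible for $|s|\ge R/2$, and $\om_\out^j$ maps it to a function of norm $\prec\kappa^j$. Since $\hat h$ commutes with all photon operators, the second condition in \eqref{hyp} follows. It also follows that a product of $j$ of the operators $H_\out,P_\out,A^0$ maps $\Pin$ to a vector of norm $\prec\kappa^j$.

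By Duhamel's formula, $\cM-(e-\hat h)$ is a linear combination of these operators with coefficients of size $1$, up to $\cO(\kappa)$. As in Lemma \ref{slow}, each commutator between the operators involved gains $\kappa$. Moving $H_\out,P_\out,A^0$ and $e-\hat h$ to the right, we obtain $\|\cM^j\Pin\|\prec\mu^j$ for all $j$. Since $\mu\ll\lambda$, the first condition follows.
\end{proof}

Put $t_1=\e^{-0.6}$ and
\begin{equation}\label{good}
\Psi_t=e^{-i(t+t_1)H}\,\theta\big((H-e)/\mu\big)\Pin .
\end{equation}
By \eqref{inter}, $\|\Psi_t-e^{-i(t+t_1)H}\cJ u\|=o(1)$ for all $t$. We have $[H,H_f^<]=\cO(\vs^{3/2})$ and $t_1\vs^{3/2}\to0$. Hence
\begin{equation}\label{initsoft}
\la\Psi_0,H_f^<\Psi_0\ra=o(1).
\end{equation}

\begin{proposition}\label{loc}
There is $L$ such that, for every $J$ and all $0\le t\le\e^{-J}$, the vector $\Psi_t$ is localized in $\cM\le\frac52\lambda$, in $|X|\le L$ and in $|q|\le0.15$, up to negligible errors. Moreover, $\|\Psi_t\|_*^2\le C\vs$. The same holds for $\Psi_t^{(j)}=\mu^{-j}(H-e)^j\Psi_t$.
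\end{proposition}
\begin{proof}
Write the resolvent as a Laplace transform and use $t_1\mu\ge\e^{-0.05}$. This gives
\[
2\pi i\,\Psi_t=\int\theta\Big(\frac{e'-e}\mu\Big)e^{-i(t+t_1)e'}(H-e'-i\gamma)^{-1}\Pin\,de'+O\big(\gamma(t+t_1)\big).
\]
Apply Theorem \ref{barrier}, with $\gamma$ an arbitrarily high power of $\e$. This proves the localization in $\cM$. The localization in $X$ and $q$ follows from $H\ge E(0)+V$ and \eqref{crude}. The last bound follows from \eqref{stat}. For $\Psi_t^{(j)}$, replace $\theta(x)$ by $x^j\theta(x)$.
\end{proof}

The cutoff $\vartheta(q)$ can now be ignored. By \eqref{fields},
\begin{equation}\label{EB}
\|A^1\Psi_t\|\le C\vs,\qquad\|\phi(i\om g^<)\Psi_t\|+\|\phi(ikg^<)\Psi_t\|\prec\vs^2+\kappa^{3/2}\prec\e^{1.01},
\end{equation}
where $g^<=g\1_{\om<\vs}$.

\subsection{The field at the position of the electron}
Let $\1_L$ be the characteristic function of $|X|\le L+1$.

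\begin{lemma}\label{memory}
Let $m\in C_c^\infty[0,\infty)$ with $m(0)=0$, and let $\e\le\Omega\le\kappa$. For $t\le\e^{-J}$,
\[
\int\om^{-1/2}m(\om/\Omega)\,b(\om,n)\Psi_t\,d\om\,dn=I_t-i\sqrt\alpha\int_0^tK_\tau\,v\Psi_{t-\tau}\,d\tau,
\]
where $K_\tau=\int m(\om/\Omega)\,\1_Le^{-i\tau H_\om}\1_L\pi_n\,d\om\,dn$, and
\[
\|K_\tau\|\le C\Omega\min\big(1,(\e\tau)^{-2}\big),\qquad\int\|I_t\|^2dt\le C\e^{-2}\la\Psi_0,H_f^<\Psi_0\ra .
\]
\end{lemma}
\begin{proof}
This is Duhamel's formula for \eqref{pull}, with cutoffs inserted by Proposition \ref{loc}. We have $e^{-i\tau H_\om}=e^{-i\tau\om}e^{i\om n\cdot x}e^{-i\tau H}e^{-i\om n\cdot x}$ and $|x|\1_L\le C/\e$. Two integrations by parts in $\om$ give the bound on $K_\tau$.

In the initial term $I_t$, write $e^{i\om n\cdot x}=1+\int_0^{n\cdot x}i\om e^{i\om y}dy$. The factor $e^{-itH}$ then drops out of the norm. Plancherel's theorem in $t$ bounds the $L^2$ norm of $I_t$ by $C(\Omega/\e)\|\om^{-1/2}m\,b\Psi_0\|$, and $|m|\le C\om/\Omega$.
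\end{proof}

Write $\|y\|_T^2=\e^2\int_0^{T/\e^2}\|y_t\|^2dt$. With $\Omega=\kappa$, the lemma gives
\begin{equation}\label{A0}
\|A^0\Psi\|_T\le C\kappa^2/\e=C\e^{0.6},
\end{equation}
and the same for $\Psi^{(j)}$.

\subsection{The velocity}
Let $Y=[\Pi,\nabla\Pi]$ and $Y_+=-(\nabla\Pi)\Pi$. Both have size $1$. Differentiating $D\Pi=0$ shows that, where $\vartheta=1$,
\begin{equation}\label{Y}
[D,Y]=\tv-\Pi^\perp\tv\Pi^\perp,\qquad[D,Y_+]=\tv\Pi,\qquad Y_+=\Pi^\perp Y_+ .
\end{equation}

\begin{proposition}\label{vel}
We have $(v-U)\Psi_t=[H,Y]\Psi_t+r_t$, where $\|r_t\|=o(1)$ for $t\le\e^{-J}$, and $\|r\|_T\prec\e^{0.495}$.
\end{proposition}
\begin{proof}
We first sharpen \eqref{comm}. Suppose that, in addition, $\nabla^2B=\cO(m\vs^{-1/2})$. Taylor's formula gives $[A,B]=\nabla B\cdot[A,q]+\cO(m\vs^2)$. By \eqref{EB},
\begin{equation}\label{comm2}
\big\|\big([H,B]-[D,B]-[\tv,B]\cdot A-[V,B]\big)\Psi_t\big\|\prec m\,\e^{1.01}.
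\end{equation}
For $B=Y$, where $m=\vs^{-1/2}$, this and \eqref{Y} give
\begin{equation}\label{rt}
\|r_t\|\prec\|A\Psi_t\|+\|\Pi^\perp\Psi_t\|+\e\vs^{-1/2}.
\end{equation}

To estimate $\Pi^\perp\Psi_t$, put $B=\Pi^\perp+Y_+\cdot A$ and $\xi=B\Psi_t$. This vector lies in the range of $\Pi^\perp$, and $B$ is local in $\cM/\lambda$. By \eqref{coer},
\[
c\|\xi\|_*^2\le|\la\xi,[H,B]\Psi_t\ra|+\mu\|\xi\|\,\|B\Psi_t^{(1)}\| .
\]
By \eqref{comm2}, the term $\Pi^\perp$ contributes $-\tv\Pi\cdot A\Psi_t$ to $\Pi^\perp[H,B]\Psi_t$, with an error $\prec\e$. By \eqref{comm} and \eqref{EB}, the term $Y_+\cdot A$ contributes
\[
\tv\Pi\cdot A\Psi_t+[\tv_j,Y_{+,l}]A_jA_l\Psi_t,
\]
with an error $\prec\e+\vs\|A\Psi_t\|$. The terms linear in $A$ cancel.

In the quadratic term, write $A_jA_l=A^1_jA_l+A^1_lA^0_j+A^0_jA^0_l$, and move each leftmost $A^1$ onto $\xi$. Its commutator with $[\tv,Y_+]$ has size $\vs$, so by \eqref{fields} it costs $\prec\sqrt\vs\|\xi\|_*$. Using $\|\xi\|\le\vs^{-1/2}\|\xi\|_*$, we obtain
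\[
\|B\Psi_t\|\prec\frac\e\vs+\vs+\frac{\kappa^{1/2}}\vs\|A^0\Psi_t\|+\frac\mu\vs\|B\Psi_t^{(1)}\| .
\]
The same holds for each $\Psi^{(j)}$. Since $\mu/\vs=\e^{0.045}$, finitely many iterations remove the last term. Now $\|A^0\Psi_t^{(j)}\|\prec\kappa^{1/2}$ gives $\|B\Psi_t\|\prec\kappa/\vs=o(1)$, and \eqref{A0} gives $\|B\Psi\|_T\prec\e^{0.495}$. Together with \eqref{rt}, this proves the proposition.
\end{proof}

Let $B_\tau$ be uniformly bounded operators such that $[H,B_\tau]$ and $\partial_\tau B_\tau$ have size $\e^{3/4}$. Since $[H,Y]$ is a time derivative, an integration by parts gives
\begin{equation}\label{avg}
\e\int_0^{S/\e}e^{i\tau H}B_\tau(v-U)\Psi_{t+\tau}\,d\tau=o(1).
\end{equation}

\begin{proposition}\label{egorov}
For $a\in C_c(\R^6)$, uniformly in $|s|\le S$ and in $t$ such that $t$ and $t+s/\e$ lie in $[0,\e^{-J}]$,
\[
\|e^{isH/\e}\Op(a)\Psi_{t+s/\e}-\Op(a\circ\Phi_s)\Psi_t\|=o(1).
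\]
\end{proposition}
\begin{proof}
We may assume that $a$ is smooth. Write $\Op(a)$ as an integral of Weyl operators in $X$ and $q$. Then $[H,\Op(a)]=\cO(\vs^{3/2})$, and by \eqref{EB}
\begin{equation}\label{Hop}
i[H,\Op(a)]\Psi_t=\e\Op(\nabla_Xa)\cdot v\Psi_t-\e\Op(\nabla V\cdot\nabla_qa)\Psi_t+o(\e).
\end{equation}
Approximate $\sE_0$ within $\delta_1$ in $C^2$ by a smooth function, and let $\Phi'$ be the corresponding flow. Differentiate $e^{is'H/\e}\Op(a\circ\Phi'_{s-s'})\Psi_{t+s'/\e}$ in $s'$, and integrate over $[0,s]$. By \eqref{Hop} and \eqref{avg}, the result has norm at most $C\delta_1+o(1)$. Here $C$ does not depend on $\delta_1$, because the first derivatives of $\Phi'$ are bounded uniformly. Now let $\delta_1\to0$.
\end{proof}

\section{The emitted radiation}\label{sec5}

Fix $K>1$ and $\beta\in C_c^\infty(0,\infty)$, with $0\le\beta\le1$ and $\beta=1$ on $[1/K,K]$. Put
\[
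Q=\dG\big(\om\,\beta(\om/\e)\big).
\]
We write $\la B\ra_t=\la\Psi_t,B\Psi_t\ra$. The symbol $o_K(1)$ denotes a quantity that tends to zero as $K\to\infty$, uniformly in $\e$, while $o(1)$ refers to $\e\to0$ at fixed $K$. Throughout, $t\le T\e^{-2}$.

Let $\mathsf P_\om=\1(H_\om\le0.01)$. In Appendix \ref{app} we prove that, for each $n$ and all $t$,
\begin{equation}\label{smooth}
\int_0^\s\Big\|\mathsf P_\om\int_0^te^{it'H_\om}y_{t'}\,dt'\Big\|^2d\om\le C\int_0^t\|y_{t'}\|^2dt' .
\end{equation}

\begin{proposition}\label{bands}
$\la H_f^<-Q\ra_t\le o_K(1)+o(1)$.
\end{proposition}
\begin{proof}
The frequencies in $[\s,\s']$ contribute at most $\la\bar N\ra_t=o(1)$. For $\om\le\s$, put $\eta_t=(\om/\alpha)^{1/2}b(\om,n)\Psi_t$. Its squared norm is the spectral density of the field energy, divided by $\alpha$. By \eqref{pull},
\[
(i\partial_t-H_\om)\eta_t=\om\,\pi_nv\Psi_t .
\]
Also $(H_\om-e)\eta_t=\mu(\om/\alpha)^{1/2}b\Psi_t^{(1)}-\om\pi_nv\Psi_t$. Since $e\le0.006$, it follows that $(1-\mathsf P_\om)\eta_t$ has norm $o(1)$. By \eqref{initsoft}, so does $\eta_0$.

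Suppose that the right side of the equation is a finite sum of terms $m(\om)y_t$. By \eqref{smooth}, each of them contributes at most $C\e^{-1}\|m\|_\infty\|y\|_T$ to the norm of $\mathsf P_\om\eta_t$. For $\om\le\e/K$, this contribution is $C/K$.

For $K\e\le\om\le\s$, we first subtract the photon cloud. Let $c(q)=\pi_nU/(1-n\cdot U)$. Given $\delta_1>0$, choose a smooth compactly supported symbol $d(X,q)$, depending smoothly on $n$ but not on $\e$, such that
\[
|(1-n\cdot U)\,d+i\nabla V\cdot\nabla_qc|\le\delta_1
\]
on the region of Proposition \ref{loc}, for small $\e$. This is possible because $\sE_\vs$ converges in $C^2$. Put
\[
B=c+\frac\e\om\Op(d),\qquad M=\pi_n+Bn^T,\qquad\tilde\eta_t=\eta_t+(B+\om MY)\Psi_t .
\]
The norm of $\tilde\eta_t-\eta_t$ is $\prec\s^{1/2}$. For any time-independent operator $B'$,
\[
(i\partial_t-H_\om)B'\Psi_t=-\big([H,B']+\om(1-n\cdot v)B'+\tfrac12\om^2B'\big)\Psi_t .
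\]
Using $(1-n\cdot U)c=\pi_nU$ and Proposition \ref{vel}, we find
\begin{multline*}
(i\partial_t-H_\om)\tilde\eta_t=\om Mr_t-\big([H,c]+\e(1-n\cdot U)\Op(d)\big)\Psi_t\\
-\frac\e\om[H,\Op(d)]\Psi_t+\cO(\s^2+\s\vs^{3/2})\Psi_t .
\end{multline*}
Every term is a finite sum of terms of the form $m(\om)y_t$. The first is $\prec\s\e^{0.495}=\e^{1.005}$ in the norm $\|\cdot\|_T$, and the last is $\prec\e^{1.02}$. By \eqref{comm2}, $[H,c]\Psi_t=i\e\nabla V\cdot\nabla_qc\,\Psi_t+o(\e)$, so the second term is at most $C\delta_1\e+o(\e)$. By \eqref{Hop}, the third is at most $C(\delta_1)\e/K$.

Thus these frequencies contribute at most $C\delta_1+C(\delta_1)/K+o(1)$ to the norm of $\eta_t$. Since $\delta_1$ is arbitrary, the claim follows.
\end{proof}

We can now compare with the energy of the electron. By \eqref{split} and Proposition \ref{loc}, $\|(e-h(X,q)-H_f^<)\Psi_t\|=o(1)$, where $h(X,q)=V(X)+\sE_0(q)$. The operator $H_f^<-Q$ is nonnegative and has bounded moments. Therefore
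\begin{equation}\label{energy}
\|(e-h(X,q)-Q)\Psi_t\|\le o_K(1)+o(1).
\end{equation}
In particular, $\Psi_t$ concentrates on the compact invariant set $\{h\le e\}$.

\begin{proposition}\label{larmor}
For $\Theta\in C_c^\infty(\R)$,
\[
\Big|\la\Theta(Q)\ra_t-\la\Theta(Q)\ra_0-\e^2\int_0^t\la\Theta'(Q)\Op(\cP)\ra_{t'}\,dt'\Big|\le o_K(1)+o(1).
\]
\end{proposition}
\begin{proof}
\emph{Step 1. Reduction to a classical expression.} We have $[H,\Theta(Q)]=\frac12\{v,[\phi(g),\Theta(Q)]\}$ and $[b(k),\Theta(Q)]=(\Theta(Q+\om\beta)-\Theta(Q))b(k)$. Expand $\Theta$ to first order and use the transversality of $g$. This gives $[H,\Theta(Q)]=\cO(\e^{3/2})$ and
\[
\frac d{dt}\la\Theta(Q)\ra_t=2\Re\big\la v\Psi_t,\,i\Theta'(Q)\,b(\om\beta g)\Psi_t\big\ra+O(\e^{5/2}).
\]
We apply Lemma \ref{memory} with $\Omega=\e$ and $m(y)=y^2\beta(y)$. By \eqref{initsoft}, the initial term contributes $o(1)$ to the time integral. The part $\tau\ge S/\e$ of the memory integral contributes $O(1/S)$.

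In the part $\tau\le S/\e$, we replace $v$ by $U$ using \eqref{avg}, and we apply Proposition \ref{egorov}. We also replace the factor $v$ on the left by $U$, using \eqref{avg} after approximating the continuous symbols by smooth ones. Letting $S\to\infty$, we obtain
\begin{equation}\label{Pbeta}
\la\Theta(Q)\ra_t-\la\Theta(Q)\ra_0=\e^2\int_0^t\la\Theta'(Q)\Op(\cP_\beta)\ra_{t'}\,dt'+o(1).
\end{equation}
Here, along a classical trajectory $\Phi_sz$ with position $X(s)$ and velocity $U(s)$,
\begin{gather*}
\cP_\beta(\Phi_sz)=2\Re\int_{-\infty}^s\mathsf k(s,s')\,ds',\qquad r(s)=s-n\cdot X(s),\\
\mathsf k(s,s')=\alpha\int dn\int_0^\infty\om^2\beta(\om)\,e^{-i\om(r(s)-r(s'))}\,U(s)\cdot\pi_nU(s')\,d\om .
\end{gather*}

\emph{Step 2. Averaging.} The kernel $\mathsf k$ is Hermitian and decays rapidly in $s-s'$. Hence $\int_0^S\cP_\beta\circ\Phi_s\,ds$ differs from $\iint_{[0,S]^2}\mathsf k$ by a term bounded uniformly in $S$. Regard $c=\pi_nU/(1-n\cdot U)$ as a function of the retarded time $r$, and let $c'=dc/dr$. An integration by parts in $r$ gives
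\[
\int_0^S\cP_\beta\circ\Phi_s\,ds=\alpha\int dn\int_0^\infty\beta(\om)\Big|\int_{r(0)}^{r(S)}e^{i\om r}c'\,dr\Big|^2d\om+O(\sqrt S).
\]
On $\{h\le e\}$, the functions $c$ are uniformly bounded, and the functions $c'$ are uniformly bounded and equicontinuous. By Plancherel's theorem, the first fact controls the frequencies $\om\le1/K$, and the second controls $\om\ge K$. Replacing $\beta$ by $1$ therefore costs at most $o_K(1)S+C$. Since $c$ is real, the resulting expression equals
\[
\pi\alpha\int dn\int|c'|^2dr=\pi\alpha\int_0^Sds\int dn\,\frac{|n\times((n-U)\times\dot U)|^2}{(1-n\cdot U)^5}=\int_0^S\cP\circ\Phi_s\,ds .
\]
The last step is Li\'enard's angular integral; see \cite[Sections 14.2, 14.3]{Ja}.

Thus the averages of $\cP_\beta$ and $\cP$ over $[0,S]$ differ by $o_K(1)$ for large $S$, uniformly on $\{h\le e\}$. By Proposition \ref{egorov}, and since $[H,\Theta'(Q)]=\cO(\e^{3/2})$, the symbol in \eqref{Pbeta} may be replaced by its average, at a cost $o(1)$. The same is true for $\cP$. This proves the proposition.
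\end{proof}

\section{Proof of Theorem \ref{main}}

We first consider the solution \eqref{good}. Part (i) follows from Proposition \ref{egorov}. In (ii) we may assume that $\Theta\in C_c^\infty$, because $h$ is bounded. Apply Proposition \ref{larmor} to the function $x\mapsto\Theta(e-x)$. The operator $Q$ commutes with $X$ and $q$. By \eqref{energy}, we may therefore replace $e-Q$ by $h(X,q)$, at a cost $o_K(1)+o(1)$. Moreover, $\|\Theta(h(X,q))-\Op(\Theta(h))\|\to0$, and similarly for products. Letting $\e\to0$ and then $K\to\infty$ gives (ii).

For smooth $a$, a time shift of order $\e^{-0.6}$ changes $\varrho_t(a)$ by $o(1)$, because $[H,\Op(a)]=\cO(\e^{0.75})$. So the theorem holds for the initial states $\cJ u$ of Section \ref{sec4}, uniformly in $u$ and $e$.

Now let $u^\e$ be as in the theorem. After a change of order $o(1)$, we may assume that its $\hat h$-spectral support lies below $E(0)+\cE_0+c_1$. Let $\theta_0\in C_c^\infty(-1,1)$ be real with $\int\theta_0^2=1$, and put $u_e=\theta_0((\hat h-e)/\mu_0)u^\e$. By Plancherel's theorem,
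\[
\int|u_e\ra\la u_e|\,\frac{de}{\mu_0}=\int e^{-i\tau\hat h}|u^\e\ra\la u^\e|e^{i\tau\hat h}\;\frac{\mu_0}{2\pi}\Big|\int\theta_0(x)e^{i\mu_0\tau x}dx\Big|^2d\tau .
\]
The right side is an average over times $\tau$ of order $1/\mu_0=\e^{-0.58}$. For such times, \eqref{inter} gives $\cJ e^{-i\tau\hat h}u^\e=e^{-i\tau H}\cJ u^\e+o(1)$. Hence the Husimi measures of $e^{-itH}\cJ u^\e$ agree, up to $o(1)$ on each test function, with a mixture of those of the vectors $e^{-itH}\cJ u_e/\|u_e\|$. Both assertions are linear in $\varrho$, and the theorem follows. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
Put $\cE'=h-E(0)$. Since $\cP\ge0$, part (ii) shows that $\varrho_t\{\cE'>2\cE_1\}\to0$. Near the minimum,
\[
\cP=\Gamma k_0|X|^2(1+o(1)),\qquad\frac d{ds}(X\cdot p)=2\cE'-2k_0|X|^2+o(\cE'),
\]
and $|X\cdot p|\le C\cE'$. So, if $\cE_1$ is small and $S$ is large, the average of $\cP$ along the flow over $[0,S]$ lies between $(1-\frac\beta2)\Gamma\cE'$ and $(1+\frac\beta2)\Gamma\cE'$ on $\{\cE'\le2\cE_1\}$. By (i), we may replace $\cP$ by this average in (ii).

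By approximation, (ii) extends to test functions that also depend on $\tau=\e^2t$. Take $F(e^{(1\mp\beta/2)\Gamma\tau}\cE')$, with $F$ smooth and increasing. In the limit, its expectation is non-increasing in $\tau$ for the upper sign, and non-decreasing for the lower sign. Choosing $F$ to be an approximate step function near $\cE$ proves the claim.
\end{proof}

\appendix
\section{Proof of Estimate \eqref{smooth}}\label{app}

We prove the dual inequality. Let $\eta\in L^2([0,\s];\cH)$ satisfy $\eta(\om)=\mathsf P_\om\eta(\om)$, and put
\[
\eta_\tau(\om)=e^{-i\tau H_\om}\eta(\om),\qquad y_\tau[\eta]=\int_0^\s\eta_\tau(\om)\,d\om .
\]
Fix $t$. Let $S_0$ and $S_1$ be the norms of the maps $\eta\mapsto y[\eta]$ and $\eta\mapsto v\,y[\eta]$, with values in $L^2(0,t)$. They are finite. We must bound $S_0$ uniformly in $t$.

We have $\frac12\|vy\|^2\le\la y,Hy\ra$, and by \eqref{pull}
\[
Hy[\eta]=y\big[(H_\om-\om-\tfrac12\om^2)\eta\big]+n\cdot v\,y[\om\eta].
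\]
Since $H_\om\ge\om$, the operator in square brackets has norm at most $0.01$ on the range of $\mathsf P_\om$. Hence $S_1^2\le2S_0(0.01S_0+\s S_1)$. For small $\e$, this gives $S_1\le S_0/2$.

Let $\mathsf H$ be the operator with kernel $\mathrm{p.v.}\,\frac1{i(\om-\om')}$. It is self-adjoint and has norm at most $\pi$. Because
\[
\frac{H_\om-H_{\om'}}{\om-\om'}=1-n\cdot v+\frac{\om+\om'}2,
\]
we obtain
\[
\frac d{d\tau}\la\eta_\tau,\mathsf H\eta_\tau\ra=\big\la y_\tau[\eta],(1-n\cdot v)\,y_\tau[\eta]\big\ra+\Re\big\la y_\tau[\om\eta],y_\tau[\eta]\big\ra .
\]
Integrating over $[0,t]$ and taking the supremum over normalized $\eta$ yields
\[
S_0^2\le2\pi+S_0S_1+\s S_0^2 .
\]
Therefore $S_0^2\le5\pi$ for small $\e$, which proves \eqref{smooth}. \qed

\end{document}
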